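\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\be}{\mathbf{e}}

\begin{document}
\title{Gerby complex tori and the Kapustin--Orlov criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A complex torus with a $B$-field determines a torus of twice the dimension, equipped with a quadratic form. Kapustin and Orlov proposed that this double controls the twisted derived category. We prove that two tori with $B$-fields are Fourier--Mukai equivalent exactly when their doubles are isometric, and that they have no other partners among compact complex manifolds with gerbes. The tori need not be algebraic and the gerbes need not be torsion. We also show that the criterion is false for abstract equivalences of categories, on every abelian variety of dimension at least two.
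\end{abstract}

\tableofcontents

\section{Introduction}

Two abelian varieties $X$ and $Y$ have equivalent derived categories if and only if there is an isomorphism $X\times X^\vee\to Y\times Y^\vee$ preserving the natural quadratic forms on first homology. Sufficiency is due to Polishchuk \cite{P} and necessity to Orlov \cite{O}.

Kapustin and Orlov \cite{KO} met the same condition when classifying the superconformal vertex algebras of flat tori. Their input is an arbitrary complex torus $X$ together with an arbitrary class $B\in H^2(X,\bR)$, which exponentiates to a gerbe $\alpha_B\in H^2(X,\cO^\times)$. The product $X\times X^\vee$ is replaced by an extension $\bD(X,B)$ of $X$ by $X^\vee$, which we call the double. They proposed isometry of doubles as the criterion for equivalence of twisted derived categories. For algebraic tori and torsion gerbes they deduced its sufficiency from Polishchuk's work.

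For $\dim X\geq2$ a very general pair $(X,B)$ satisfies neither restriction. Outside the algebraic torsion case the extension $\bD(X,B)$ need not split up to isogeny. If $\alpha_B$ has infinite order there are no nonzero twisted vector bundles. Moreover, there is no representability theorem, so it matters whether an equivalence is required to have a kernel. We answer the question in both of its meanings.
\begin{itemize}
\item \emph{For equivalences given by invertible kernels, the criterion holds without restriction} (Theorem~\ref{main}). We assume only that one side is a torus with a $B$-field. The other side may be any compact complex manifold with any $\cO^\times$-gerbe.
\item \emph{For abstract equivalences, the criterion is not necessary} (Theorem~\ref{abstract}). On any abelian variety of dimension at least two, all very general $B$-fields give the same twisted derived category, although their doubles fall into uncountably many isometry classes.
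\end{itemize}

We build the kernel from an explicit factor of automorphy on a subtorus of $X\times Y$. In the other direction, we show that the double acts transitively on every partner. We then recover the quadratic form as a winding number attached to a loop of autoequivalences. Neither step uses a polarization.

\subsection*{Relation to other works}

The closest results concern abelian varieties with torsion Brauer classes. Besides \cite{P,O,KO}, see the papers of Lane \cite{La} and of Li, Lu and Tang \cite{LLT}.

Particular equivalences are known in the analytic setting. Ben-Bassat, Block and Pantev \cite{BBP} extend Mukai's duality to complex tori and to their formal gerby and non-commutative deformations. Non-formal versions are due to Block \cite{Bl} and to Antweiler and Block \cite{AB}, and Ben-Bassat \cite{BB} constructs twisted dualities for families of tori. Our concern is the classification of all commutative partners. Verbitsky \cite{V} showed that non-isomorphic generic tori can have equivalent categories of untwisted coherent sheaves. Theorem~\ref{abstract} produces a similar phenomenon on every abelian variety of dimension at least two, where there are plenty of subvarieties.

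Several of our tools are analytic versions of known ones. The sheaves of Section~\ref{ss:sheaves} are twisted forms of the semi-homogeneous bundles of Matsushima \cite{Ma} and Mukai \cite{Mu}. Attaching kernels to Lagrangian subgroups is Polishchuk's idea \cite{P}. Transporting a connected group of autoequivalences across an equivalence is the method of Orlov \cite{O} and Rouquier \cite{R}. The invertibility criterion in the appendix follows Bondal--Orlov \cite{BO} and Bridgeland \cite{Br}.

\subsection*{Notation and terminology}

\begin{description}
\item[$X=V/\Lambda$] a complex torus of dimension $g$. The complex structure of $V$ is $J$.
\item[$V^*$, $\Lambda^*$] the real dual of $V$ and the lattice dual to $\Lambda$.
\item[$\be(x)$] the number $\exp(2\pi i x)$.
\item[$t_v$] translation by $v$.
\item[$(M,\alpha)$] a \emph{twisted manifold}: a compact connected complex manifold with an $\cO^\times$-gerbe.
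\item[$\sD(M,\alpha)$] the derived category of $\alpha$-twisted $\cO_M$-modules with bounded coherent cohomology.
\end{description}

\section{The classical ingredients}

A \emph{kernel} from $(M,\alpha)$ to $(N,\beta)$ is an object of $\sD(M\times N,\alpha^{-1}\boxtimes\beta)$. Kernels define integral transforms and are composed by convolution, with unit $\cO_\Delta$. In every direct image involved, the gerbe is pulled back from the target. Grauert's theorem and base change therefore apply locally on the target, whatever the order of the gerbe.

We call two twisted manifolds \emph{Fourier--Mukai equivalent} if there is a kernel between them which is invertible under convolution. Such a kernel induces an equivalence $\sD(M,\alpha)\simeq\sD(N,\beta)$. A \emph{family} of kernels over a complex manifold $S$ is an object on $S\times M\times N$ with the same twisting. A \emph{graph kernel} is a twisted line bundle on the graph of an automorphism.

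For $E,F\in\sD(M,\alpha)$ the complex $R\mathcal Hom(E,F)$ is untwisted and perfect. In particular Serre duality holds. On a torus of dimension $g$ it reads
\[
\op{Ext}^i(E,F)\cong\op{Ext}^{g-i}(F,E)^\vee .
\]

We use two standard facts.
\begin{enumerate}
\item[(i)] A non-trivial line bundle in $\op{Pic}^0$ of a complex torus has no cohomology. For a proof without algebraicity see \cite[\S2]{BBP}.
\item[(ii)] (Stone--von Neumann.) Let $A$ be a $\bQ$-valued alternating form on a lattice $N$, and let $N_0=\{\lambda\in N: A(\lambda,N)\subset\bZ\}$. There are finite-dimensional irreducible unitary projective representations $(R,\rho)$ of $N$ with
\begin{equation}\label{rho}
\rho(\lambda')\rho(\lambda)=\be\bigl(\tfrac12A(\lambda,\lambda')\bigr)\rho(\lambda+\lambda').
\end{equation}
Each satisfies $(\dim R)^2=[N:N_0]$. The representation $\op{End}R$ is the sum of the distinct characters $\be(A(\lambda,\cdot))$, $\lambda\in N/N_0$.
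\end{enumerate}

\section{Gerby complex tori and their doubles}

\subsection{The double}

Identify $H^2(X,\bR)$ with the space of real alternating forms $B$ on $V$. Let $\alpha_B$ be the gerbe given by the cocycle $\be(\frac12B)$ on $\Lambda$. Concretely, an $\alpha_B$-twisted sheaf is an $\cO_V$-module $F$ with isomorphisms $u_\lambda:F\to t_\lambda^*F$, for $\lambda\in\Lambda$, such that
\begin{equation}\label{tw}
t_\lambda^*(u_{\lambda'})\circ u_\lambda=\be\bigl(\tfrac12B(\lambda,\lambda')\bigr)u_{\lambda+\lambda'}.
\end{equation}
The class of $\alpha_B$ is the exponential of $B^{0,2}\in H^2(X,\cO)$. Since $H^2(X,\bR)\to H^2(X,\cO)$ is onto, these are all the gerbes with zero class in $H^3(X,\bZ)$.

Let $G=V\oplus(V^*\otimes\bC)$. For $(v,\xi)\in G$ define
\[
T_{v,\xi}(F,u_\lambda)=\bigl(t_v^*F,\ \be(\xi(\lambda))\,t_v^*u_\lambda\bigr).
\]
This is a strict action of the additive group $G$, given by a holomorphic family of graph kernels. Two kinds of elements act by functors isomorphic to the identity.
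\begin{itemize}
\item If $\xi:V\to\bC$ is complex linear, multiplication by the function $\be(\xi)$ is an isomorphism $\op{id}\to T_{0,\xi}$.
\item If $\lambda\in\Lambda$ and $\mu\in\Lambda^*$, then \eqref{tw} shows that
\begin{equation}\label{iota}
u_\lambda:\op{id}\longrightarrow T_{\lambda,\,\mu-B(\lambda,\cdot)}
\end{equation}
is an isomorphism.
\end{itemize}
The quotient of $G$ by $\op{Hom}_\bC(V,\bC)$ is $W=V\oplus V^*$, with complex structure $(v,\xi)\mapsto(Jv,-\xi\circ J)$. This complex structure preserves the quadratic form $q(v,\xi)=\xi(v)$.

\begin{defn}
The \emph{double} of $(X,B)$ is the complex torus $\bD(X,B)=W/\Gamma_B$, where
\[
\Gamma_B=\{(\lambda,\mu-B(\lambda,\cdot)):\lambda\in\Lambda,\ \mu\in\Lambda^*\}.
\]
An \emph{isometry} of doubles is an isomorphism of complex Lie groups whose differential preserves $q$. A complex subtorus of $\bD(X,B)$ is \emph{Lagrangian} if it has dimension $g$ and $q$ vanishes on its Lie algebra.
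\end{defn}

On $\Gamma_B$ the form $q$ is $\mu(\lambda)$, so $\Gamma_B$ is an even unimodular lattice. There is an exact sequence
\[
0\to X^\vee\to\bD(X,B)\to X\to0,\qquad X^\vee=V^*/\Lambda^*=\op{Pic}^0(X).
\]
For $a\in G$, the kernel of $T_a$ is isomorphic to $\cO_\Delta$ if and only if $a$ maps to zero in $\bD(X,B)$. Indeed, its support forces $v\in\Lambda$, and \eqref{iota} then reduces the claim to the usual description of $\op{Pic}^0(X)$. When only its isomorphism class matters, we write $T_a$ also for $a\in\bD(X,B)$.

\subsection{Factors of automorphy and Lagrangian subtori}\label{ss:sheaves}

Let $\bL\subset\bD(X,B)$ be Lagrangian, with Lie algebra $L\subset W$. Let $Z=U/\Lambda_U$ be its image in $X$, where $\Lambda_U=\Lambda\cap U$. Since $L$ is maximal isotropic, there is a real alternating form $F$ on $U$ with
\[
L=\{(v,\xi):v\in U,\ \xi|_U=F(v,\cdot)\}.
\]
Because $L$ is complex, $F$ has type $(1,1)$. Because $L$ is spanned by vectors of $\Gamma_B$, the form $A=F+B|_U$ is rational on $\Lambda_U$. Neither $F$ nor $B|_U$ need be rational.

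Let $H$ be the Hermitian form on $U$, linear in the first variable, with $\op{Im}H=-F$. Choose $(R,\rho)$ as in \eqref{rho} for $(\Lambda_U,A)$. On $\cO_U\otimes R$ put
\begin{equation}\label{factor}
u_\lambda(z)=\rho(\lambda)\exp\Bigl(\pi H(z,\lambda)+\frac\pi2H(\lambda,\lambda)\Bigr).
\end{equation}
In the product $u_{\lambda'}(z+\lambda)u_\lambda(z)$, the exponentials contribute the multiplier $\be(-\frac12F(\lambda,\lambda'))$ and $\rho$ contributes $\be(\frac12A(\lambda,\lambda'))$. So \eqref{tw} holds, and we obtain a twisted vector bundle on $Z$. Let $E_\bL$ be its direct image on $X$.

\begin{lem}\label{brane}
For any choice of $\rho$, the sheaf $E=E_\bL$ has the following properties.
\begin{itemize}
\item[{\bf(a)}] $\op{End}(E)=\bC$ and $T_aE\cong E$ for $a\in\bL$. For $a\notin\bL$ we have $\op{Ext}^\bullet(E,T_aE)=0$.
\item[{\bf(b)}] The Kodaira--Spencer map of the family $T_aE$ induces an injection $W/L\to\op{Ext}^1(E,E)$.
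\item[{\bf(c)}] The square of the rank of $E$ on $Z$ is $|\pi_0(\bL\cap X^\vee)|$.
\end{itemize}
\end{lem}

\begin{proof}
Let $a=(v,\xi)\in W$. If $v\notin U+\Lambda$, the supports of $E$ and $T_aE$ are disjoint. Otherwise we may assume $v\in U$. Translation by $v$ multiplies \eqref{factor} by $\exp(\pi H(v,\lambda))$. We have
\[
\pi H(v,\lambda)=\pi H(\lambda,v)-2\pi iF(v,\lambda),
\]
and the first term on the right is complex linear in $\lambda$. Hence
\begin{equation}\label{transl}
T_aE\cong E\otimes P_a,
\end{equation}
where $P_a\in\op{Pic}^0(Z)$ has character $\be(\xi|_U-F(v,\cdot))$. Since $H(v,\lambda)$ is holomorphic in $v$, this also identifies the corresponding holomorphic families, locally on the parameter space.

The normal bundle of $Z$ is trivial with fibre $V/U$. By (ii),
\[
\mathcal Ext^j(E,T_aE)\cong\textstyle\bigwedge^j(V/U)\otimes\bigoplus_\chi P_a\otimes P_\chi ,
\]
where $\chi$ runs once through the characters $\be(A(\lambda,\cdot))$. By (i), all Ext groups vanish unless
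\[
\xi|_U-F(v,\cdot)\in A(\Lambda_U,\cdot)+\Lambda_U^*.
\]
As $\Lambda^*\to\Lambda_U^*$ is onto, this condition says exactly that $a\in L+\Gamma_B$. Taking $a=0$ gives $\op{End}(E)=\bC$, and \eqref{transl} gives invariance under $\bL$. This proves (a).

The image of the Kodaira--Spencer class of $(v,\xi)$ in $H^0(\mathcal Ext^1(E,E))=V/U$ is $\pm v$. If $v\in U$, then by \eqref{transl} the class is $\xi|_U-F(v,\cdot)$ in
\[
U^*\cong H^1(Z,\cO)\subset H^1(Z,\mathcal End\,E)\subset\op{Ext}^1(E,E).
\]
This proves (b).

Finally, $\bL\cap X^\vee$ is the kernel of $\bL\to Z$. Its component group is the cokernel of $L\cap\Gamma_B\to\Lambda_U$. The image of this map consists of those $\lambda$ for which $A(\lambda,\cdot)$ is integral, so (c) follows from (ii).
\end{proof}

\subsection{The quadratic form as a winding number}

Let $(\cT_s)_{s\in\bC}$ be a family of graph kernels on a twisted manifold. Assume that
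\[
\cT_s\circ\cT_t\cong\cT_t\circ\cT_s\quad\text{for all }s,t,
\qquad \cT_0\cong\cT_1\cong\cO_\Delta .
\]
The lines $\op{Hom}(\cT_s\circ\cT_t,\cT_t\circ\cT_s)$ form a holomorphic line bundle $\mathcal N$ on $\bC^2$. We restrict it to the real triangle $0\leq t\leq s\leq1$.

The bundle $\mathcal N$ has a canonical trivialization on each side. On $s=t$ take the identity. On $s=1$ choose an isomorphism $\iota:\cO_\Delta\to\cT_1$ and take
\begin{equation}\label{side}
\cT_1\circ\cT_t\xrightarrow{(\iota\cT_t)^{-1}}\cT_t\xrightarrow{\ \cT_t\iota\ }\cT_t\circ\cT_1 .
\end{equation}
This does not depend on $\iota$, which is unique up to a scalar. On $t=0$ do the same with $\cT_0$. At each vertex both kernels are isomorphic to the unit, and the two trivializations agree there.

Let $w(\cT)\in\bZ$ be the winding number of this section along the counterclockwise boundary, measured in any trivialization of $\mathcal N$ over the triangle. The definition uses only convolution in families and its unit. Hence for any invertible kernel $K$,
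\begin{equation}\label{winv}
w(K\circ\cT\circ K^{-1})=w(\cT).
\end{equation}

\begin{lem}\label{wind}
Let $\gamma\in\Gamma_B\subset G$ and $\cT_s=T_{s\gamma}$. Then $w(\cT)=-q(\gamma)$.
\end{lem}

\begin{proof}
Write $\gamma=(\lambda,\xi)$. The strict commutativity of the action of $G$ trivializes $\mathcal N$. In this trivialization our section equals $1$ on the sides $s=t$ and $t=0$.

On the side $s=1$ take $\iota=u_\lambda$, as in \eqref{iota}. For a twisted sheaf $F$, the map $\cT_t(\iota_F)$ is the pullback of $u_\lambda$ under translation by $t\lambda$. The map $\iota_{\cT_tF}$ is the structure map of $\cT_tF$, which is $\be(t\xi(\lambda))$ times that pullback. So \eqref{side} is the scalar $\be(-tq(\gamma))$, for $0\leq t\leq1$.
\end{proof}

\section{The equivalence of categories}

\subsection{The main theorem}

\begin{thm}\label{main}
Let $X$ be a complex torus, let $B\in H^2(X,\bR)$, and let $(Y,\beta)$ be any twisted manifold. The following are equivalent.
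\begin{itemize}
\item[{\bf(a)}] $(X,\alpha_B)$ and $(Y,\beta)$ are Fourier--Mukai equivalent.
\item[{\bf(b)}] $Y$ is a complex torus, $\beta\cong\alpha_{B'}$ for some $B'\in H^2(Y,\bR)$, and there is an isometry $\bD(X,B)\to\bD(Y,B')$.
\end{itemize}
If they hold, an isometry exists for every $B'$ with $\beta\cong\alpha_{B'}$.
\end{thm}

\noindent{\bf Proof that (b) implies (a).}
We use primes for the data attached to $Y$. Let $\varphi$ be an isometry. The map $(v,\xi)\mapsto(v,-\xi)$ induces an isomorphism $a\mapsto\bar a$ from $\bD(X,B)$ to $\bD(X,-B)$ which reverses the sign of $q$. Hence
\[
\bL=\{(\bar a,\varphi(a)):a\in\bD(X,B)\}
\]
is Lagrangian in the double of $(X\times Y,(-B)\oplus B')$. Put $K=E_\bL$. It is a twisted bundle on the image $Z$ of $\bL$ in $X\times Y$. This subtorus surjects onto both factors, so $K$ is flat over $X$ and over $Y$.

We first identify the restriction $K_0$ of $K$ to $\{0\}\times Y$. Let $\bL_0=\varphi(X^\vee)$, a Lagrangian subtorus of $\bD(Y,B')$. The fibre of $Z$ over $0\in X$ is the image $Z_0=U_0/\Lambda_{U_0}$ of $\bL_0$ in $Y$. In particular it is connected. The form on $U_0$ attached to $\bL_0$ is the restriction of the form $F$ attached to $\bL$, as one sees by taking vectors of $L$ with $v=0$. Thus $K_0$ is given by \eqref{factor} for $\bL_0$, with the representation $\rho|_{\Lambda_{U_0}}$.

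This representation is irreducible. Indeed,
\[
\bL\cap(X^\vee\times Y^\vee)\cong\bL_0\cap Y^\vee,
\]
so by Lemma~\ref{brane}(c) it has the dimension of an irreducible one. Therefore $K_0=E_{\bL_0}$.

For $a\in\bD(X,B)$ with image $x\in X$, the invariance of $K$ under $\bL$ gives
\[
K_x\cong T_{-\varphi(a)}K_0,
\]
and locally this is an isomorphism of families. Now $\varphi$ identifies $X$ with $\bD(Y,B')/\bL_0$. By Lemma~\ref{brane}, the sheaves $K_x$ are simple and pairwise orthogonal, and their Kodaira--Spencer maps are injective. Exchanging the factors gives the same statements for the restrictions to $X\times\{y\}$. By Lemma~\ref{crit}, $K$ is invertible. \hfill$\Box$

\medskip
\noindent{\bf Proof that (a) implies (b).}
Let $K$ be an invertible kernel, and write $\bD=\bD(X,B)$. Consider the family
\[
S_a=K\circ T_a\circ K^{-1},\qquad a\in G,
\]
of kernels on $(Y,\beta)$. The elements $a$ for which $S_a$ is a graph kernel form a subgroup of $G$. It is open by Lemma~\ref{graph}, so it is all of $G$. By the same lemma the underlying automorphisms define a holomorphic action of $G$ on $Y$. This action factors through $\bD$.

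\medskip
\noindent{\bf Step 1.} \emph{The action is transitive, and $Y$ is a torus.}

Fix $y\in Y$ and let $E\in\sD(X,\alpha_B)$ correspond to $\cO_y$. Then $\op{Ext}^\bullet(E,E)=\bigwedge^\bullet T_yY$, so Serre duality on $X$ gives $\dim Y=g$.

Let $Q\subset\bD$ be the identity component of the stabilizer of $y$. It is a complex subtorus, and $T_aE\cong E$ for $a\in Q$. We claim that $\dim Q\leq g$. Let $Q_1$ be the identity component of $Q\cap X^\vee$, and let $k=\dim Q_1$.

Choose a nonzero cohomology sheaf $F$ of $E$, an irreducible component $Z$ of its support, and a K\"ahler resolution $\widetilde Z\to Z$. The pullback of $F$ to $\widetilde Z$ has rank $r>0$. For $P\in Q_1$ we have $F\otimes P\cong F$. Taking determinants shows that $P^r$ is trivial on $\widetilde Z$. Since $Q_1$ is divisible, the map $Q_1\to\op{Pic}^0(\widetilde Z)$ is zero.

By Hodge symmetry, the holomorphic one-forms of the quotient torus $Q_1^\vee$ of $X$ vanish on $\widetilde Z$. So $Z$ lies in a fibre of $X\to Q_1^\vee$, and $\dim Z\leq g-k$. On the other hand, the image of $Q$ in $X$ has dimension $\dim Q-k$. It is connected and preserves the support of $F$, so it preserves $Z$. This proves the claim.

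The orbit map $\bD/\op{Stab}(y)\to Y$ is therefore an injective immersion of a compact torus of dimension at least $g$ into a connected manifold of dimension $g$. It is an isomorphism. We give $Y=V'/\Lambda'$ the resulting group structure, so that $G$ acts by translations.

\medskip
\noindent{\bf Step 2.} \emph{The gerbe $\beta$ comes from a $B$-field.}

Let $m:G\times Y\to Y$ be the action. The family $S$ is a twisted line bundle on the graph of $m$, so $m^*\beta=\op{pr}_Y^*\beta$ in $H^2(G\times Y,\cO^\times)$.

Put $h=d\log\beta\in H^2(Y,\Omega^1)$. Apply $d\log$ to the last equality, contract with a tangent vector to $G$, and restrict to $\{0\}\times Y$. By Step 1 we find that the contraction of $h$ with every $v\in V'$ vanishes in $H^2(Y,\cO)$. As $\Omega^1_Y$ is trivial, $h=0$.

Let $c\in H^3(Y,\bZ)$ be the topological class of $\beta$. The exponential sequence gives $c^{0,3}=0$, and $c^{1,2}$ is a nonzero constant times $h$. Since $c$ is real and $H^3(Y,\bZ)$ is torsion free, $c=0$. So $\beta\cong\alpha_{B'}$ for some $B'$. Fix any such $B'$, and let $T'$ denote the action of $G'$ on $\alpha_{B'}$-twisted sheaves.

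\medskip
\noindent{\bf Step 3.} \emph{The doubles are isomorphic.}

There is a complex linear map $v':G\to V'$ such that $S_a\circ T'_{-v'(a),0}$ is supported on the diagonal. This family is a line bundle on $G\times Y$, trivial over $a=0$. Its classifying map $G\to Y^\vee$ is a holomorphic homomorphism, so it lifts to a complex linear map $\xi':G\to V'^*\otimes\bC$.

Put $\psi=(v',\xi'):G\to G'$. Line bundles on $G$ are trivial, so the see-saw principle gives an isomorphism of families
\begin{equation}\label{conj}
K\circ T_a\circ K^{-1}\cong T'_{\psi(a)}.
\end{equation}
One of $T_a$ and $T'_{\psi(a)}$ is the unit kernel exactly when the other is. Hence $\psi$ induces an injective homomorphism $\varphi:\bD(X,B)\to\bD(Y,B')$. Both tori have dimension $2g$, so $\varphi$ is an isomorphism.

\medskip
\noindent{\bf Step 4.} \emph{The map $\varphi$ is an isometry.}

Let $\gamma\in\Gamma_B$ have image $\gamma'\in\Gamma_{B'}$. Then $\psi(\gamma)-\gamma'$ lies in $\op{Hom}_\bC(V',\bC)$. So the families $T'_{s\psi(\gamma)}$ and $T'_{s\gamma'}$, for $s\in\bC$, are isomorphic. By \eqref{conj}, \eqref{winv} and Lemma~\ref{wind}, we get $q(\gamma')=q(\gamma)$. A quadratic form on $W$ is determined by its values on $\Gamma_B$, and the theorem follows. \hfill$\Box$

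\subsection{Fourier--Mukai partners}

\begin{cor}
Let $X$ be a complex torus and let $B\in H^2(X,\bR)$.
\begin{itemize}
\item[{\bf(a)}] A compact connected complex manifold $Y$ carries a gerbe making it Fourier--Mukai equivalent to $(X,\alpha_B)$ if and only if $Y\cong\bD(X,B)/\bL$ for a Lagrangian subtorus $\bL$.
\item[{\bf(b)}] Up to isomorphism, only finitely many $Y$ occur with the trivial gerbe.
\end{itemize}
\end{cor}

\begin{proof}
(a) Necessity follows from the theorem, with $\bL=\varphi^{-1}(Y^\vee)$.

Conversely, let $\bL$ be Lagrangian. The form $q$ comes from a Hermitian form of signature $(g,g)$, so $L$ has a complex isotropic complement $V'$. This identifies $W$ with $V'\oplus V'^*$, compatibly with $q$ and the complex structure. Let $\Lambda'$ be the projection of $\Gamma_B$ to $V'$. Since $\Gamma_B$ is even and unimodular, $\Gamma_B\cap L=\Lambda'^*$, and this sublattice has an isotropic complement in $\Gamma_B$. The complement is the graph over $\Lambda'$ of a real alternating form $-B'$. Thus $\bD(X,B)=\bD(V'/\Lambda',B')$.

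(b) Such a $Y$ is a direct factor of $\bD(X,B)\cong Y\times Y^\vee$. It is therefore the image of an idempotent in the ring $\mathcal R=\op{End}\bD(X,B)$. Let $\mathfrak n$ be the intersection of $\mathcal R$ with the radical of $\mathcal R\otimes\bQ$. This ideal is nilpotent, so idempotents which are conjugate modulo $\mathfrak n$ are conjugate. The ring $\mathcal R/\mathfrak n$ is an order in a semisimple algebra. By the Jordan--Zassenhaus theorem it has finitely many conjugacy classes of idempotents.
\end{proof}

\section{Equivalences without kernels}

A gerbe restricts the possible supports of twisted sheaves. For formal deformations of the trivial gerbe this was observed in \cite[\S5.3]{BBP}. We show that a very general gerbe on an abelian variety allows only supports of dimension at most one, and that sheaves with such supports do not detect the gerbe.

\begin{thm}\label{abstract}
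Let $X$ be an abelian variety of dimension at least two. Let $\op{Coh}_{\leq1}(X)$ be the category of coherent sheaves with support of dimension at most one. For all $B$ outside a countable union of proper affine subspaces of $H^2(X,\bR)$, there are exact $\bC$-linear equivalences
\[
\op{Coh}(X,\alpha_B)\simeq\op{Coh}_{\leq1}(X),\qquad
\sD(X,\alpha_B)\simeq D^b(\op{Coh}_{\leq1}(X)).
\]
The doubles of these pairs $(X,B)$ form uncountably many isometry classes.
\end{thm}

\begin{proof}
{\bf Step 1.} \emph{Supports.}
Fix a translation invariant K\"ahler form $\omega$. For an irreducible subvariety $Z$ of dimension $k\geq2$, put
\[
N_Z=\Bigl\{b\in H^{0,2}(X):\int_Zb\wedge\bar b\wedge\omega^{k-2}=0\Bigr\}.
\]
The integrand is semidefinite, so $N_Z$ is the space of constant $(0,2)$-forms vanishing on the smooth locus of $Z$. It is a proper linear subspace, and it depends only on the homology class of $Z$. We exclude all $B$ such that $(B-c)^{0,2}\in N_Z$ for some $Z$ and some $c\in H^2(X,\bQ)$. These are countably many proper affine conditions.

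Suppose that a coherent $\alpha_B$-twisted sheaf has such a $Z$ as a component of its support. Let $\widetilde Z$ be a projective resolution of $Z$. The determinant of the pulled back sheaf trivializes a positive power of $\alpha_B|_{\widetilde Z}$. Hence $B|_{\widetilde Z}-c'$ has type $(1,1)$ for some $c'\in H^2(\widetilde Z,\bQ)$.

The image of $H^2(X,\bQ)$ is a direct summand of the polarizable Hodge structure $H^2(\widetilde Z,\bQ)$. Projecting to it, we may take $c'$ to be the pullback of a class $c\in H^2(X,\bQ)$. Then $(B-c)^{0,2}\in N_Z$, which we excluded. So all coherent $\alpha_B$-twisted sheaves have support of dimension at most one.

\medskip\noindent
{\bf Step 2.} \emph{Trivializing the gerbe on all curves at once.}
Let $\mathcal S$ be the directed set of closed subspaces $C\subset X$ of dimension at most one, not necessarily reduced. Represent $B^{0,2}$ by a \v Cech cocycle $b$ on a finite Stein cover $\mathfrak U$. Consider the double complex
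\[
\mathcal C^{i,j}=\prod_{C_0\subset\dots\subset C_i}\check C^j(\mathfrak U,\cO_{C_0}),
\]
where the product runs over chains in $\mathcal S$. There is a spectral sequence converging to its total cohomology, with
\[
E_2^{i,j}={\varprojlim}^{\,i}\,H^j(C,\cO_C).
\]
Higher limits of a directed inverse system of finite-dimensional vector spaces vanish \cite[\S7]{J}. Also $H^2(C,\cO_C)=0$ for all $C\in\mathcal S$. So the total complex has no second cohomology.

The cocycle $(b|_C)_C$ is therefore a coboundary. That is, there are one-cochains $a_C$ and zero-cochains $h_{CC'}$ with
\[
\delta a_C=b|_C,\qquad a_{C'}|_C-a_C=\delta h_{CC'},\qquad h_{CC''}=h_{CC'}+h_{C'C''}|_C
\]
for $C\subset C'\subset C''$. Exponentiating gives $\alpha_B$-twisted line bundles $\cL_C$ on the spaces $C$, with transitive isomorphisms $\cL_{C'}|_C\cong\cL_C$.

Every coherent sheaf with support of dimension at most one, twisted or not, is an $\cO_C$-module for some $C$. By Step 1, tensoring with the $\cL_C$ gives the first equivalence.

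\medskip\noindent
{\bf Step 3.} \emph{Derived categories.}
We show that $D^b(\op{Coh}(X,\alpha_B))\to\sD(X,\alpha_B)$ is an equivalence. By the effaceability criterion \cite[3.1.16]{BBD}, it suffices to check the following. For coherent twisted sheaves $F,F'$ and $i>0$, every class in $\op{Ext}^i(F,F')$ is killed by pullback along some surjection from a coherent twisted sheaf onto $F$.

Choose $C\in\mathcal S$ whose ideal $I$ annihilates $F$ and $F'$, and let $C_n$ be defined by $I^n$. For $m\gg0$ there is a surjection $\cL_C(-m)^{\oplus N}\to F$, and $F'\otimes\cL_C^{-1}(m)$ has no higher cohomology. An $I$-torsion module over a Noetherian ring has no higher local cohomology. Since $X$ is compact, cohomology commutes with direct limits, and we get
\[
\varinjlim_n\op{Ext}^i(\cL_{C_n}(-m),F')=H^i\bigl(X,F'\otimes\cL_C^{-1}(m)\bigr)=0 .
\]
So the surjection $\cL_{C_n}(-m)^{\oplus N}\to F$ kills the given class for $n\gg0$.

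\medskip\noindent
{\bf Step 4.} \emph{Counting doubles.}
Identify $\Gamma_B$ with $\Lambda\oplus\Lambda^*$, and let $I_B$ be the resulting complex structure on $(\Lambda\oplus\Lambda^*)\otimes\bR$. Its off-diagonal block is $B(J\cdot,\cdot)+B(\cdot,J\cdot)$, which determines $B^{0,2}$. Isometric doubles have complex structures conjugate under an integer matrix. So each isometry class accounts for only countably many values of $B^{0,2}$. Step 1 leaves uncountably many values.
\end{proof}

\appendix

\section{Two lemmas on kernels}

The algebraic versions of these lemmas are in \cite{R} and \cite{BO,Br}. We include proofs which use neither projectivity nor twisted vector bundles.

\begin{lem}\label{graph}
Let $\mathcal K$ be a family of kernels on $(Y,\beta)$ over a complex manifold $S$. The set $S^\circ$ of points $s$ for which $\mathcal K_s$ is a graph kernel is open. Over it, $\mathcal K$ is a twisted line bundle on the graph of a holomorphic map $S^\circ\times Y\to Y$.
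\end{lem}

\begin{proof}
Let $s_0\in S^\circ$. After shrinking $S$, the support of $\mathcal K$ is finite over $S\times Y$, with a single point over each $(s_0,y)$. Locally on $S\times Y$ we can therefore trivialize the gerbe near the support and push $\mathcal K$ forward. The result is a perfect complex with derived fibre $\bC$ at $(s_0,y)$. So it is a line bundle near that point.

Finite direct image is exact and faithful, so $\mathcal K$ is a sheaf there. Local coordinates on the last factor $Y$ act on the line bundle by holomorphic functions. These functions define a map $f$, and $\mathcal K$ is a line bundle on its graph. As $Y$ is compact, this holds over a neighbourhood of $s_0$. The map $f_s$ remains an automorphism for $s$ near $s_0$.
\end{proof}

\begin{lem}\label{crit}
Let $X$ and $Y$ be complex tori of dimension $g$ with gerbes. Let $K$ be a kernel which is a sheaf flat over both factors. Suppose that
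\[
\op{End}(K_x)=\bC,\qquad \op{Ext}^\bullet(K_x,K_{x'})=0\quad\text{for }x\neq x',
\]
and that the Kodaira--Spencer maps $T_xX\to\op{Ext}^1(K_x,K_x)$ are injective. Suppose the same holds for the family $(K_y)_{y\in Y}$. Then $K$ is invertible.
\end{lem}

\begin{proof}
Let $K^\dagger$ be the transpose of $K^\vee[g]$, and put $M=K^\dagger\circ K$. The derived fibre of $M$ at $(x,x')$ is $R\op{Hom}(K_{x'},K_x)[g]$. Thus $M$ is locally a complex of free modules in degrees $-g,\dots,0$, and its support is the diagonal, which has codimension $g$. By the acyclicity lemma $M$ is a sheaf. Since $\op{Ext}^g(K_x,K_x)=\bC$, it is locally cyclic, say $M\cong\cO/I$ with $I\subset I_\Delta$.

Restrict a minimal free complex for $M$ to a slice $X\times\{x\}$. Up to sign, the linear part of its last differential at $x$ is the pairing
\[
T_xX\otimes\op{Ext}^{g-1}(K_x,K_x)\to\op{Ext}^g(K_x,K_x)
\]
given by the Kodaira--Spencer map and the Yoneda product. By Serre duality it has no kernel in $T_xX$. So $I$ restricts to the maximal ideal of $x$ on the slice, and Nakayama's lemma gives $I=I_\Delta$.

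Hence $K^\dagger\circ K$ is a line bundle on the diagonal, and so is invertible. The same argument applies to $K\circ K^\dagger$. Thus $K$ has both a left and a right inverse.
\end{proof}

\end{document}
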